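\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}\newcommand{\HH}{\mathfrak H}
\newcommand{\EE}{\mathcal E}\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fD}{\mathfrak D}
\newcommand{\bD}{\mathbf D}\newcommand{\bB}{\mathbf B}
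\newcommand{\bv}{\mathbf v}\newcommand{\bw}{\mathbf w}
\newcommand{\bs}{\mathbf s}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\nrd}{nrd}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{center}
{\LARGE Special values of Selberg zeta functions\\[3pt]
of compact arithmetic surfaces\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The special values of the Selberg zeta function of an arithmetic surface
are expected to have an arithmetic meaning. Formulas are known for some
modular curves and some very symmetric compact surfaces. Over a totally real
field, Arakelov theory gives only the product of these values over all
conjugates of the surface. We determine, up to an algebraic factor, the
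leading coefficient at every positive integer for every individual compact
arithmetic surface, and in particular its determinant of the Laplacian. The
answer involves a partial derivative at $-1$ of Shintani's zeta function in
several variables. The proof compares the real places of the field by means
of Borcherds products and an Eisenstein form on the space of positive
definite matrices.
\end{abstract}

\section{Introduction}

The Selberg zeta function of a compact hyperbolic surface $X$ is
\[
 Z_X(s)=\prod_\gamma\prod_{n\ge0}\bigl(1-e^{-(s+n)l(\gamma)}\bigr),
\]
where $\gamma$ runs over the oriented primitive closed geodesics. It has a
simple zero at $s=1$, and $Z_X'(1)$ is an explicit multiple of the
regularized determinant of the Laplacian \cite{DP,Sarnak}. Our subject is the
problem of evaluating $Z_X'(1),Z_X(2),Z_X(3),\dots$ for arithmetic $X$. It
goes back to questions of Fried \cite{Fried} on the number-theoretic content
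of the special values of $Z_X(s)/Z_X(s+1)$; see \cite[\S1]{Freixas}.

The model is genus one. The determinant of the Laplacian of the flat torus
$\C/(\Z+\Z\tau)$ is $(\im\tau)^2|\eta(\tau)|^4$. When the torus has complex
multiplication, the Chowla--Selberg formula expresses this number, up to an
algebraic factor, through the logarithmic derivative of a Dirichlet
$L$-function at $0$.

For hyperbolic surfaces, Freixas i Montplet \cite{Freixas} evaluated $Z'(1)$
up to an algebraic factor for certain modular curves of prime level, and he
and von Pippich \cite{FvP} evaluated it for $\mathrm{PSL}_2(\Z)$. Kalvin
\cite{Kalvin} recently found exact formulas for the Bolza surface and the
Klein quartic. For a Shimura curve over a totally real field $F$, one can
combine the arithmetic Riemann--Roch theorem with the height formula of
Kudla--Rapoport--Yang \cite{KRY} for $F=\Q$, or of Yuan \cite{Yuan} in
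general. But a height is a sum over all places. For $F\ne\Q$ one therefore
obtains only a product over $[F:\Q]$ Shimura curves, which are in general
not commensurable. The purpose of this article is to separate the factors.

Let $F$ be totally real of degree $d$, with ring of integers $\OO$ and group
of totally positive units $\OO_+^\times$. We embed $F$ in $\R^d$ by
$\xi\mapsto(\xi_1,\dots,\xi_d)$. Choose a fundamental domain $D_0$ for
$\OO_+^\times$ on $\R_{>0}^d$ made of finitely many rational cones, and let
$\fb$ run over fractional ideals representing the narrow class group. Then
$\zeta_F(s)=\sum_\fb N\fb^{-s}\sum_{\xi\in\fb^{-1}\cap D_0}N\xi^{-s}$.
Replacing $N\xi^{-s}$ by $\prod_k\xi_k^{-s_k}$, differentiating in $s_j$ and
returning to the diagonal leads to
\begin{equation}\label{eq:ell}
 \zeta_{F,j}(s)=-\sum_\fb N\fb^{-s}
   \sum_{\xi\in\fb^{-1}\cap D_0}\frac{\log\xi_j}{N\xi^{s}},
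 \qquad \ell_j=\frac{\zeta_{F,j}(-1)}{\zeta_F(-1)}.
\end{equation}
Let $\LL$ be the $\Q$-vector space of logarithms of positive real algebraic
numbers. We shall see that $\zeta_{F,j}$ is holomorphic at $-1$ and that the
class of $\ell_j$ in $\R/\LL$ does not depend on the choices. The analogous
decomposition of a derivative at $s=0$ was studied by Yoshida \cite{Yoshida}
and Yamamoto \cite{Yamamoto}, and Yoshida conjectured that its terms give
periods of CM abelian varieties.

Let $B$ be a quaternion division algebra over $F$ which is split at the first
real place and ramified at the others. Let $\OO_B^1$ be the group of elements
of reduced norm one in a maximal order $\OO_B$. A compact arithmetic surface
is a quotient $X=\Gamma\backslash\HH$ of the upper half-plane by a
torsion-free group $\Gamma\subset\mathrm{PSL}_2(\R)$ commensurable with the
image of such a group $\OO_B^1$. We do not assume that $\Gamma$ is a
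congruence group. The curve $X$ has genus $g\ge2$ and a unique model over
$\Qb$. We metrize its canonical bundle $\omega$ by $\|dz\|=\im z$. For
$k\ge1$, choose a $\Qb$-basis $\alpha_1,\dots,\alpha_{r_k}$ of
$H^0(X,\omega^k)$ and put
\[
 G_k=\det\Bigl(\int_X\langle\alpha_i,\alpha_l\rangle\,dA\Bigr)_{i,l},
\]
where $dA$ is the hyperbolic area. Write $Z_X^*(1)=Z_X'(1)$ and
$Z_X^*(k)=Z_X(k)$ for $k\ge2$. The notation $a\sim b$ means
$a/b\in\Qb^\times$.

\begin{theorem}\label{thm:main}
For every compact arithmetic surface $X$ and every integer $k\ge1$,
\begin{equation}\label{eq:main}
 Z_X^*(k)\sim\pi^{-r_k-(2k-1)(g-1)}\,G_k\,
 \exp\Bigl(-\tfrac23(g-1)(6k^2-6k+1)\,\ell_1\Bigr).
\end{equation}
In particular, the Laplacian $\Delta$ of $X$ satisfies
\begin{equation}\label{eq:det}
 {\det}'\Delta\sim\pi^{-g}\,G_1\,
 \exp\Bigl((g-1)\bigl(4\zeta'(-1)-\tfrac12-\tfrac23\ell_1\bigr)\Bigr).
\end{equation}
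If $F/\Q$ is Galois, then $\ell_1$ may be replaced by
$\zeta_F'(-1)/(d\,\zeta_F(-1))$.
\end{theorem}

We do not determine the algebraic factors.

The proof runs as follows. Deligne's Riemann--Roch isometry reduces
\eqref{eq:main} to the evaluation of an archimedean height
$\hgt(X)\in\R/\LL$. Let $X_j$ be a surface attached to the quaternion algebra
which is split at the $j$th real place and has the same finite ramification
as $B$. Yuan's theorem gives $\sum_j\hgt(X_j)$, so we need only the
differences of these heights. Following Kudla \cite{Kudla} and
Bruinier--Kudla--Yang \cite{BKY}, we use a Borcherds product to write
$\hgt(X_j)$ as a regularized integral of a nonholomorphic modular form
$\Theta_j$. To evaluate such an integral by Stokes' theorem one needs a
modular primitive of the integrand. The derivative of a Hilbert Eisenstein
series provides one only for $\sum_j\Theta_j$.

We construct a modular primitive for combinations $\sum_ja_j\Theta_j$ with
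$\sum_ja_j=0$. We integrate an Eisenstein form for $\mathrm{SL}_d(\Z)$ over a
Shintani domain, with the weight $\sum_ja_j\log t_j$. The form is a variant
of those of Sczech \cite{Sczech}, Nori \cite{Nori},
Bergeron--Charollois--Garc\'\i a \cite{BCG} and Branchereau \cite{Br1}; the
last author also pairs such forms with weak Maass forms in \cite{Br2}. Our
weight is not invariant under units, so a boundary term appears. By a
vanishing theorem of Li and Sun \cite{LS} it is cancelled by a rational
chain, and we show that this chain contributes only rational numbers. The
constant term of the primitive then produces the numbers $\ell_j$.

Section~\ref{sec:shintani} obtains the partial derivatives as limits of theta
integrals. Section~\ref{sec:height} expresses the height as a regularized
integral. Section~\ref{sec:eis} constructs the primitive and compares the
real places. Section~\ref{sec:proof} completes the proof of
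Theorem~\ref{thm:main}. In Sections~\ref{sec:shintani} and~\ref{sec:eis} and
Subsections~\ref{sec:theta} and~\ref{sec:reg} we assume $d\ge2$. For $d=1$ we
simply have $\ell_1=\zeta'(-1)/\zeta(-1)$.

\section{The partial derivatives and their analytic expression}
\label{sec:shintani}

Here we justify the definition \eqref{eq:ell} and prove the limit formula
(Proposition~\ref{prop:limit}) which will compute the constant term in
Section~\ref{sec:eis}. We write $\langle x,\xi\rangle=\sum_jx_j\xi_j$ and
$N(x)=\prod_jx_j$, also for complex vectors. The sign $\equiv$ denotes
congruence modulo $\LL$.

\subsection{Smoothing and independence of the choices}

A \emph{Shintani set} is a finite disjoint union of relatively open
simplicial cones generated by totally positive elements of $F$. It is a
\emph{Shintani domain} for a subgroup $U\subset\OO_+^\times$ of finite index
if it is a fundamental domain for $U$ on $\R_{>0}^d$. Let $\psi$ be a
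rational linear combination of characteristic functions $1_\fa$ of fractional
ideals. Put
\[
 \zeta(s;\psi,D)=\sum_{\xi\in D\cap F}\frac{\psi(\xi)}{N\xi^s},\qquad
 \zeta_j(s;\psi,D)=-\sum_{\xi\in D\cap F}\frac{\psi(\xi)\log\xi_j}{N\xi^s}.
\]
Shintani \cite{Shintani} proved that, for every Shintani set $D$, the
function $\zeta(s;\psi,D)$ continues meromorphically and is holomorphic at
$-1$, with a rational value there.

Let $\fa^*$ be the lattice dual to $\fa$. Define $\psi^\vee$ by linearity
from $1_\fa^\vee=\operatorname{vol}(\R^d/\fa)^{-1}1_{\fa^*}$. Poisson
summation then reads
\begin{equation}\label{eq:poisson}
 \sum_x\psi^\vee(x)H(x)
 =\sum_\xi\psi(\xi)\int_{\R^d}H(x)e^{-2\pi i\langle x,\xi\rangle}dx .
\end{equation}

Fix an $\OO_+^\times$-invariant rational simplicial fan $\Sigma$ decomposing
$\R_{>0}^d$, with finitely many orbits of cones \cite[Ch.~II]{AMRT}. We
generate its rays by primitive elements of $\OO$. We use a version of the
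smoothing of Cassou-Nogu\`es \cite{CN} with two primes. By Chebotarev's
theorem there are prime ideals $\fp=(\varpi)$ and $\fq=(\varpi')$ with
totally positive generators, whose norms $p\ne q$ are arbitrarily large
primes. Put
\[
 (S\psi)(\xi)=\sum_\beta m_\beta\psi(\xi/\beta),\qquad
 (\beta,m_\beta)=(q/\varpi',1),\ (q,-1),\ (q\varpi/\varpi',-p),\ (q\varpi,p).
\]
The four elements $\beta$ are integral and totally positive. The function
\[
 E(s)=\sum_\beta m_\beta N\beta^{-s}=q^{-ds}(q^s-1)(1-p^{1-s})
\]
does not vanish at $-1$. We call $\psi$ \emph{smoothed} if it is a rational
combination of functions $S1_\fa$ with $\fa$ prime to $pq$.

A family of elements of $\OO\setminus\fp$ is \emph{good} if it is linearly
independent over $\Q$, and any $d-1$ or fewer of its members are linearly
independent in $\OO/q\fq^{-1}\simeq\mathbb F_q^{d-1}$.

\begin{lemma}\label{lem:good}
\textup{(i)} If $\psi$ is smoothed and $v_1,\dots,v_d$ is good, then
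$\psi^\vee$ vanishes on each hyperplane $\langle x,v_i\rangle=0$, and $\psi$
vanishes on the span of any $d-1$ of the $v_i$.

\textup{(ii)} If $p$ and $q$ are large, the generators of every cone of
$\Sigma$ form a good family.
\end{lemma}

\begin{proof}
(i) The function $\psi^\vee$ is a combination of functions
$1_{\fc^*}-1_{(\fp\fc)^*}$ with $\fc$ prime to $p$. For $x$ in its support,
the form $\langle x,\cdot\rangle$ is $p$-integral on $\fp$ but not on
$\OO=\fp+\Z v_i$. Hence $\langle x,v_i\rangle\ne0$.

Locally at $q$, an element $\xi$ of the support of $\psi$ lies in $q\fq^{-1}$
but not in $q\OO$. Suppose that $\xi$ is a rational combination of $d-1$ of
the $v_i$. For some $e\ge0$ the coefficients of $q^e\xi$ are $q$-integral and
not all divisible by $q$. This is a nontrivial relation in $\OO/q\fq^{-1}$, a
contradiction.

(ii) Goodness is invariant under units, so only finitely many cones matter.
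Their generators lie outside $\fp$ when $p$ is large. Let
$v_1,\dots,v_{d-1}$ generate a cone, and let $0\ne x\in\OO$ be orthogonal to
them. For large $q$, the element $x$ is prime to $q$, the prime $q$ is
unramified, and the $v_i$ are independent modulo $q\OO$. A relation modulo
$q\fq^{-1}$ would then give $v\in q\fq^{-1}\setminus q\OO$ with $\Tr(xv)=0$.
This is impossible, since $q\fq^{-1}/q\OO$ is a direct factor $\mathbb F_q$
of $\OO/q\OO$, on which the trace is injective.
\end{proof}

From now on $p$ and $q$ are large enough for (ii). The next lemma uses the
fact that $\zeta_j(s;\psi,C)$ is entire when $\psi$ is smoothed and $C$ is a
$d$-dimensional cone of $\Sigma$. This is proved independently in
Proposition~\ref{prop:limit}.

\begin{lemma}\label{lem:choices}
Let $D$ be a Shintani domain for $U$. Then $\zeta_j(s;\psi,D)$ continues
meromorphically and is holomorphic at $-1$. The class
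\[
 \Lambda_j(\psi)=\zeta_j(-1;\psi,D)/[\OO_+^\times:U]\in\R/\LL
\]
is independent of $U$ and $D$, and
$\Lambda_j(\psi(\cdot/\beta))=N\beta\,\Lambda_j(\psi)$ for every totally
positive $\beta\in F$. Consequently $\ell_j$ is well defined in $\R/\LL$, and
\begin{equation}\label{eq:sumell}
 \ell_1+\dots+\ell_d\equiv\zeta_F'(-1)/\zeta_F(-1).
\end{equation}
\end{lemma}

\begin{proof}
For a Shintani set $C$ and $\re s>1$,
\[
 \zeta_j(s;\psi(\cdot/\beta),\beta C)
 =N\beta^{-s}\bigl(\zeta_j(s;\psi,C)-\log\beta_j\cdot\zeta(s;\psi,C)\bigr).
\]
Two Shintani domains for $U$ can be cut into finitely many Shintani sets
which correspond under units. A union of translates of $D_0$ is one such
domain. By Shintani's theorem, it follows that the functions
\[
 \zeta_j(s;\psi,D)-[\OO_+^\times:U]\,\zeta_j(s;\psi,D_0),\qquad
 \zeta_j(s;\psi(\cdot/\beta),D)-N\beta^{-s}\zeta_j(s;\psi,D)
\]
are meromorphic, and holomorphic at $-1$ with values in $\LL$.

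It remains to prove the continuation. We may take $\psi=1_\fa$ with $\fa$
prime to $pq$, and $D$ a union of cones of $\Sigma$. By Lemma~\ref{lem:good},
only the $d$-dimensional cones contribute to $\zeta_j(s;S\psi,D)$, so this
function is entire. It differs from $E(s)\zeta_j(s;\psi,D)$ by a meromorphic
function which is holomorphic at $-1$, and $E(-1)\ne0$.

Thus $N\fb\,\Lambda_j(1_{\fb^{-1}})$ depends only on the narrow class of
$\fb$. Finally, $\sum_j\zeta_{F,j}(-1)-\zeta_F'(-1)$ is a rational
combination of the numbers $\log N\fb$, which gives \eqref{eq:sumell}.
\end{proof}

\subsection{A limit formula}

Let $\PP$ be the cone of positive definite real symmetric $d\times d$
matrices. Let $\mathcal W$ be the space of real functions on $\R^d$ which are
positively homogeneous of degree $d$ and locally H\"older continuous of
exponent $1/2$. It contains the $\Q$-space $W$ of homogeneous polynomials of
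degree $d$ with rational values on $F$, and $N\in W$. Given
$a_1,\dots,a_d\in\R$ with $\sum_ja_j=0$, put
\begin{equation}\label{eq:uR}
 u(\mu)=\sum_ja_j\log|\mu_j|,\qquad R(\mu)=N(\mu)u(\mu).
\end{equation}
Then $R\in\mathcal W$.

Fix a smoothed function $\psi$. For $h_1,\dots,h_d\in\PP$ and
$P\in\mathcal W$, write $h_t=\sum_it_ih_i$ and define
\begin{equation}\label{eq:I}
 I(h_1,\dots,h_d;P)=\int_{\R_{>0}^d}\sum_x\psi^\vee(x)P(h_tx)
   e^{-\pi\langle h_tx,x\rangle}\det(h_1x,\dots,h_dx)\,dt .
\end{equation}
Apart from the factor $\psi^\vee(x)$, the contribution of $x\ne0$ is the
integral of $P(\mu)e^{-\pi\langle\mu,x\rangle}d\mu$ over the oriented cone
spanned by $h_1x,\dots,h_dx$. It is $O(|x|^{-2d})$, so \eqref{eq:I} converges
absolutely. All vectors $hx$ with $h\in\PP$ lie in one open half-space, where
oriented simplicial cones satisfy the cocycle relation almost everywhere.
Hence $I$ is an alternating cocycle in $h_1,\dots,h_d$.

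\begin{proposition}\label{prop:limit}
Let $v_1,\dots,v_d$ be good, let $h_i\in\PP$, and put
$h_i^\delta=(1-\delta)v_iv_i^{\mathsf T}+\delta h_i$. For $P\in\mathcal W$
the limit $I_0(P)=\lim_{\delta\to0^+}I(h_1^\delta,\dots,h_d^\delta;P)$
exists, and the following hold.

\textup{(i)} If $P\in W$, then $I_0(P)\in\Q$.

\textup{(ii)} Suppose that the $v_i$ are totally positive and
$\det(v_1,\dots,v_d)>0$, and let $C$ be the open cone which they generate.
Then $\zeta_j(s;\psi,C)$ is entire, and
\[
 I_0(R)=-(-4)^d\sum_ja_j\zeta_j(-1;\psi,C).
\]
\end{proposition}

\begin{proof}
\emph{Coordinates.} Let $\bv$ be the matrix with columns $v_i$. Within this
proof we write $\mu=\bv m$, use the coordinates $x_i=\langle x,v_i\rangle$,
and transform the matrices $h_i$ accordingly. Put
$\psi_0(\xi)=\psi(\bv\xi)$ and $\phi=|\det\bv|\,\psi^\vee$. For a suitable
integer $n$, both functions are supported on $n^{-1}\Z^d$ and are
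$n\Z^d$-periodic, and on that lattice
\[
 \phi(x)=n^{-d}\sum_{\xi\in n^{-1}\Z^d/n\Z^d}
   \psi_0(\xi)e^{-2\pi i\langle x,\xi\rangle}.
\]
By Lemma~\ref{lem:good}, both vanish whenever a coordinate is zero. Hence
each has sum zero over a period in every coordinate direction. It follows
that $\psi_0$ is a sum of products of rational-valued functions of one
variable which vanish at $0$ and have sum zero over a period.

\emph{Passage to the limit.} Let $0\le\delta\le1/2$, and put $T=\max_it_i$
and $s_i=t_i+\delta T$. The matrix $\sum_it_ih_i^\delta$ lies between two
fixed positive multiples of $\operatorname{diag}(s_i)$. With
$z_i=s_i^{1/2}x_i$, the summand in \eqref{eq:I} is
$\sgn(\det\bv)\,\phi(x)T^{d/2}\prod_is_i^{-1/2}H(z)$, where
\[
 H(z)=P(\bv M_0z)\det(M_1z,\dots,M_dz)e^{-\pi Q(z)}.
\]
Here $Q$ stays in a compact set of positive definite forms. The matrices
$M_i$ stay bounded, because $s_i\le2T$ and $\delta(s_i/s_l)^{1/2}\le1$.
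Therefore, uniformly in $t$ and $\delta$,
\[
 |H(z)-H(z')|\ll|z-z'|^{1/2}
   \bigl(e^{-\kappa|z|^2}+e^{-\kappa|z'|^2}\bigr)
\]
for some $\kappa>0$.

Group the terms into periods in the direction for which $s_i$ is smallest.
Since $\phi$ has sum zero on each period, this estimate gains a factor
$(\min_is_i)^{1/4}\le\prod_is_i^{1/(4d)}$. Moreover,
$\sum_{0\ne x\in n^{-1}\Z}e^{-\kappa sx^2}\ll s^{-1/2}e^{-\kappa's}$ for some
$\kappa'>0$. As $s_i\ge t_i$, the integrand of \eqref{eq:I} is
\[
 \ll T^{d/2}\prod_it_i^{-1+1/(4d)}e^{-\kappa't_i}.
\]
By dominated convergence, $I_0(P)$ exists and equals the integral at
$\delta=0$.

\emph{The integral at $\delta=0$.} Insert the factor $\prod_it_i^\eta$ with
$0<\eta\le1$. The sum and the integral then converge absolutely, and we
substitute $m_i=t_ix_i$. By Abel summation in each variable, the sums
\[
 \sum_{x:\ x_im_i>0\text{ for all }i}\phi(x)
   \prod_i\sgn(x_i)|x_i|^{-\eta}e^{-\pi m_ix_i}
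\]
are $O(e^{-\pi\sum_i|m_i|/n})$, uniformly for $0\le\eta\le1$. Let $\rho(m)$
be this sum at $\eta=0$. Letting $\eta\to0$ gives
\begin{equation}\label{eq:I0}
 I_0(P)=\sgn(\det\bv)\int_{\R^d}P(\bv m)\rho(m)\,dm .
\end{equation}
Summing geometric series, and using that $\phi$ vanishes on the coordinate
hyperplanes, we find on every orthant the same expression
\[
 \rho(m)=n^{-d}\sum_{\xi\in n^{-1}\Z^d/n\Z^d}\psi_0(\xi)
   \prod_i\frac1{e^{\pi(m_i+2i\xi_i)/n}-1}.
\]
This function is real and regular on $\R^d$. It is periodic in the imaginary
directions and decays exponentially in the real directions. Its iterated
residue at $m=-2i\xi$ is $\pi^{-d}\psi_0(\xi)$.

\emph{Residues.} For a factor in one variable and $r>0$, moving the contour
downwards gives
\[
 \int_\R e^{-irm/2}\rho(m)\,dm=-2i\sum_{\xi>0}\psi_0(\xi)e^{-r\xi}.
\]
The last sum is a rational function of $e^{-r/n}$ over $\Q$. Expanding at
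$r=0$ shows that $\int m^e\rho(m)\,dm\in i^{e+1}\Q$. For $P\in W$, the
polynomial $P(\bv m)$ is homogeneous of degree $d$ with rational
coefficients. So \eqref{eq:I0} lies in $i^{2d}\Q=\Q$, which proves (i).

In case (ii), we have $\re(i\mu_l)>0$ for all $l$ when all $\im m_i<0$. Take
principal branches and a small $\eta>0$. For large $\re s$, moving the $d$
contours downwards in turn gives
\[
 \int_{(\R-i\eta)^d}\log(i\mu_j/2)\prod_l(i\mu_l/2)^{-s}\rho(m)\,dm
   =-(-2i)^d\zeta_j(s;\psi,C).
\]
The left-hand side is entire in $s$. Put $s=-1$, let $\eta\to0$, divide by
$(i/2)^d$ and take real parts. We obtain
\[
 \int_{\R^d}N(\mu)\log(|\mu_j|/2)\rho(m)\,dm=-(-4)^d\zeta_j(-1;\psi,C).
\]
Multiplying by $a_j$ and summing over $j$ proves (ii).
\end{proof}

\section{The archimedean height and Borcherds products}
\label{sec:height}

We now define the height of a single surface and express it as a regularized
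integral over a modular curve (Proposition~\ref{prop:borcherds}).

\subsection{The height}

Let $X$ be a compact hyperbolic surface defined over $\Qb$. The first Chern
form of $\omega$ is $c_1=dA/2\pi$, of total mass $2g-2$. For $z\in X(\Qb)$
put $\hgt(z)=-\log\|\theta\|\in\R/\LL$, where $\theta$ is any nonzero
cotangent vector at $z$ defined over $\Qb$. Extend this linearly to divisors.
Define $\hgt(X)\in\R/\LL$ by
\begin{equation}\label{eq:ht}
 2k(2g-2)\hgt(X)=-\int_X\log\|\alpha\|\,c_1+\hgt(\dv\alpha),
\end{equation}
where $k\ne0$ and $\alpha$ is a nonzero rational section of $\omega^k$ over
$\Qb$.

This does not depend on $k$ or $\alpha$. Indeed, let
$\varphi\in\Qb(X)^\times$, and let $\alpha$ be a rational section of $\omega$
over $\Qb$ whose divisor is disjoint from $\dv\varphi$. Green's formula gives
\[
 \int_X\log|\varphi|\,c_1
 =\log|\varphi|(\dv\alpha)-\log\|\alpha\|(\dv\varphi)\equiv\hgt(\dv\varphi).
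\]

A nonconstant map between curves of genus at least two over $\Qb$ is defined
over $\Qb$, and an unramified one is a local isometry. Hence the heights of
points and of surfaces are preserved by finite unramified coverings. The
height of a surface is also unchanged by complex conjugation.

Let $\fD$ be the product of the finite primes at which $B$ ramifies. Let
$B_j$ be the quaternion algebra ramified exactly at these primes and at the
real places other than the $j$th, so that $B_1=B$. By the preceding
paragraph, all arithmetic surfaces attached to $B_j$ have the same height. We
denote it by $\hgt_j$.

\subsection{The average of a theta function}\label{sec:theta}

Fix $j$ and one of the four elements $\beta$. On $B_j$ consider the rational
quadratic form $Q(b)=\Tr_{F/\Q}(\beta\nrd b)$, with bilinear form
$[\,,\,]$. Its signature is $(4d-2,2)$, and $\OO_{B_j}$ is an even lattice of
square determinant. Identify the completion of $B_j$ at the $j$th place with
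$M_2(\R)$. For $z,z'\in\HH$, the real and imaginary parts of
\[
 \bw(z,z')=\begin{pmatrix}z&-zz'\\1&-z'\end{pmatrix}
\]
span a negative plane. Let $Q_{z,z'}$ be the corresponding majorant of $Q$.
With $y=\im\tau$, the Siegel theta function
\[
 \theta(\tau;z,z')
 =y\sum_{b\in\OO_{B_j}}e^{2\pi iQ(b)\re\tau-2\pi yQ_{z,z'}(b)}
\]
is modular of weight $2d-2$, with trivial character, on $\Gamma_0(M)$ for
every sufficiently divisible $M$. Let $\Theta_{j,\beta}(\tau)$ be its mean
value over $z\in\OO_{B_j}^1\backslash\HH$.

For $\nu\in F^\times$ put
\[
 \sigma(\nu)=\sum_{\nu\in\fc\subset\OO,\ (\fc,\fD)=1}N\fc,\qquad
 e_\nu(\tau)=e^{2\pi i\Tr(\nu)\re\tau-2\pi y\sum_l|\nu_l|}.
\]
Put also $\zeta_\fD=\zeta_F(-1)\prod_{\mathfrak l\mid\fD}(1-N\mathfrak l)$,
a negative rational number.

\begin{lemma}\label{lem:theta}
The function $\Theta_{j,\beta}$ does not depend on $z'$, and
\[
 \Theta_{j,\beta}(\tau)=y-\frac{2^d}{4\pi\zeta_\fD}
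 \sum_{\nu:\ \nu_l>0\text{ for }l\ne j}
 \frac{\sigma(\nu/\beta)}{|\nu_j|}\,e_\nu(\tau).
\]
\end{lemma}

\begin{proof}
For $b\ne0$ put $\nu=\beta\nrd b$, which is nonzero. Then
$Q_{z,z'}(b)=\sum_{l\ne j}\nu_l+|\nu_j|\cosh r$. Here $r$ is the distance
from $z$ to whichever of $bz'$ and $b\bar z'$ lies in $\HH$.

By Eichler's norm theorem and strong approximation, the elements
$b\in\OO_{B_j}$ with a given $\nu$ form $\sigma(\nu/\beta)$ orbits under left
multiplication by $\OO_{B_j}^1$ if $\nu_l>0$ for all $l\ne j$. Otherwise
there are none. The area of $\OO_{B_j}^1\backslash\HH$ is
$-2^{3-d}\pi\zeta_\fD$. For these facts see \cite[Ch.~III, IV]{Vigneras}.
Since $-1$ acts trivially on $\HH$, each orbit unfolds to twice an integral
over $\HH$. The lemma now follows from
$\int_\HH e^{-a\cosh r}dA=2\pi e^{-a}/a$.
\end{proof}

\subsection{The regularized integral}\label{sec:reg}

Choose a weakly holomorphic modular form $f=\sum_nf_ne^{2\pi in\tau}$ of
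weight $2-2d$ on $\Gamma_0(M)$ such that
\[
 f\text{ vanishes at all cusps other than }\infty,\qquad
 f_n\in\Z\ \ (n\le0),\qquad f_0\ne0 .
\]
Such a form exists. By Serre duality, a finitely supported sequence
$(f_n)_{n\le0}$ occurs if and only if $\sum_{n\ge0}f_{-n}b_n=0$ for every
$\sum_nb_ne^{2\pi in\tau}$ in $M_{2d}(\Gamma_0(M))$; compare
\cite[Theorem~3.1]{Bor99}. This space has a rational basis and contains no
nonzero constant. Hence $b_0$ is, on this space, a fixed rational combination
of finitely many $b_n$ with $n>0$.

Let $\mathcal F_Y$ be a fundamental domain for $\Gamma_0(M)$, made of
translates of the standard domain for $\mathrm{SL}_2(\Z)$ truncated at height
$Y$. Put
\[
 \Phi_{j,\beta}=\lim_{Y\to\infty}
 \Bigl(\int_{\mathcal F_Y}f\,\Theta_{j,\beta}\,dA-f_0\log Y\Bigr).
\]

\begin{proposition}\label{prop:borcherds}
There is an absolute real constant $\kappa_0$ such that
$\Phi_{j,\beta}\equiv f_0(2\hgt_j+\kappa_0)$.
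\end{proposition}

\begin{proof}
Induce $f$, placed in the component of the zero coset, to a modular form for
$\mathrm{SL}_2(\Z)$ with values in the Weil representation attached to
$\OO_{B_j}$. Its terms of nonpositive exponent are those of $f$, and they lie
in that component. As the weight is negative, they determine the form. By
\cite{McGraw}, its coefficients are therefore rational with bounded
denominators. We may replace $f$ by a multiple, so we assume that they are
sufficiently divisible integers, and we write $f_0=2k$. The regularized theta
lift \cite{Bor98} of the induced form is
\[
 \Phi(z,z')=\lim_{Y\to\infty}
 \Bigl(\int_{\mathcal F_Y}f(\tau)\theta(\tau;z,z')\,dA-f_0\log Y\Bigr).
\]

Let $\mathrm{Sh}$ be the GSpin Shimura variety of the lattice $\OO_{B_j}$,
and let $\boldsymbol\omega$ be its tautological line bundle. We use the
theorem of Howard and Madapusi Pera \cite[Theorem~A]{HM}. It provides a
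rational section $\Psi$ of $\boldsymbol\omega^{f_0}$, defined over $\Q$, such
that $\Phi=-2\log\|\Psi\|$. The metric is
$\|\bw\|^2=\kappa_1|[\bw,\bar\bw]|$ for an absolute constant $\kappa_1$. The
divisor of $\Psi$ is supported on the loci $[b,\bw]=0$ with
$b\in\OO_{B_j}$ and $Q(b)>0$.

Let $X_j$ be the quotient of $\HH$ by a sufficiently small congruence
subgroup of $\OO_{B_j}^1$. The map $X_j\times X_j\to\mathrm{Sh}$ given by
$\bw$ comes from a morphism of connected Shimura data, so it is defined over
$\Qb$ \cite{Deligne79}. The bundle $\boldsymbol\omega$ is an isotropic line
in the flat automorphic bundle attached to the quadratic space. That bundle,
its connection and its bilinear form are defined over $\Q$; see
\cite[\S\S3--4]{HM}. Hence
\[
 \bw^{\otimes2}\longmapsto
 [\partial_z\bw,\partial_{z'}\bw]\,dz\otimes dz'=-\beta_j\,dz\otimes dz'
\]
identifies the pullback of $\boldsymbol\omega^2$ with
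$\omega\boxtimes\omega$ over $\Qb$. Since
$[\bw,\bar\bw]=-4\beta_j\im z\im z'$, the first metric is $4\kappa_1$ times
the second.

Fix $z'$ above a point of $X_j(\Qb)$. The equation $[b,\bw(z,z')]=0$ means
$z=bz'$. So the restriction of $\Psi$ to $X_j\times\{z'\}$ is
$\alpha\otimes\theta'^{\,k}$, where $\theta'$ is an algebraic cotangent
vector at $z'$ and $\alpha$ is a nonzero rational section of $\omega^k$ over
$\Qb$. The zeros and poles of $\alpha$ are points $bz'$. Each of them is
related to $z'$ by an unramified correspondence, so it has the same height.
Thus $\hgt(\dv\alpha)=k(2g-2)\hgt(z')$, where $g$ is the genus of $X_j$. By
\eqref{eq:ht}, the mean value of $\log\|\Psi\|$ on $X_j\times\{z'\}$ is
congruent to
\[
 \bigl(-2k\hgt_j+k\hgt(z')\bigr)-k\hgt(z')+k\log\kappa_1 .
\]
The mean value of $\Phi(\cdot,z')$ is therefore congruent to
$f_0(2\hgt_j-\log\kappa_1)$.

It remains to interchange the mean value and the limit in $Y$. Only the strip
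$y\ge1$ at $\infty$ needs attention. Its contribution is
\[
 \sum_{b\ne0}f_{-Q(b)}\int_1^Y
   e^{-2\pi y(Q_{z,z'}(b)-Q(b))}\frac{dy}y .
\]
The coefficients $f_n$ grow subexponentially and vanish for $n\ll0$. For $z$
in a compact set, the sum thus converges uniformly in $z$ and $Y$ once
finitely many terms are removed. Each removed term converges monotonically to
a function with at most a logarithmic singularity. This justifies the
interchange.
\end{proof}

\section{An Eisenstein form and its integral over a Shintani domain}
\label{sec:eis}

In this section we evaluate the differences of the regularized integrals
(Proposition~\ref{prop:compare}). We take $p$ and $q$ prime to $\fD$ and to
the ideals $\fb$, and we take $q$ larger than a bound depending only on $d$
which appears in Lemma~\ref{lem:chain}. Let $\operatorname{mob}$ be the
M\"obius function on ideals, and put
\[
 \chi(c,\xi)=\sum_\fb N\fb\,1_\fb(c)
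   \sum_{\fe\mid\fD}\operatorname{mob}(\fe)\,(S1_{\fe\fb^{-1}})(\xi),
 \qquad \psi=\chi(0,\cdot),\qquad n_\beta=m_\beta N\beta .
\]
The function $\psi$ is smoothed. We write $\chi^\vee(c,x)$ for the transform
of $\chi$ in the second variable.

An element $\gamma$ of $\mathrm{SL}(\OO)\simeq\mathrm{SL}_d(\Z)$ acts on
$\xi$, $v$ and $\mu$ by $\gamma$, on $c$ and $x$ by $\gamma^{-\mathsf T}$,
and on $\PP$ by $h\mapsto\gamma h\gamma^{\mathsf T}$. Let $\GG$ be a
principal congruence subgroup of sufficiently divisible level. Then $\GG$ is
torsion free, preserves $\chi$, and acts trivially on $\OO/pq\OO$. Moreover,
distinct generators of a cone of $\Sigma$ lie in distinct $\GG$-orbits. Put
$U=\GG\cap\OO_+^\times$ and $w=[\OO_+^\times:U]$, and let $D$ be a Shintani
domain for $U$ made of cones of $\Sigma$.

We shall need two identities:
\begin{align}
 \sum_{(c,\xi)\bmod U,\ c\xi=\nu}\chi(c,\xi)|N\xi|
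   &=2^dw\sum_\beta n_\beta\,\sigma(\nu/\beta)
   \qquad(\nu\in F^\times),\label{eq:count}\\
 \zeta_j(-1;\psi,D)&\equiv wE(-1)\zeta_\fD\,\ell_j .\label{eq:psi}
\end{align}
For the first, note that the pairs $(\fb,\xi\bmod\OO_+^\times)$ with $\xi$ of
prescribed signs correspond bijectively to the fractional ideals $\xi\fb$.
The second follows from Lemma~\ref{lem:choices}, because for each $\fe$ the
ideals $\fb\fe^{-1}$ again represent the narrow class group.

Finally, we choose $u$ as in \eqref{eq:uR}, subject to
\begin{equation}\label{eq:u}
 \sum_ja_j=0,\qquad u(U)\subset\Q .
\end{equation}

\subsection{The Shintani chain and its correction}

Call a finite set of pairs $(v_i,h_i)\in\OO\times\PP$ \emph{admissible} if
the following two conditions hold.
\begin{enumerate}
\item[(a)] The family $(v_i)$ is good.
\item[(b)] For all $c,\xi\in F^\times$, the vector $\xi$ together with any
$d-1$ or fewer of the vectors $h_ic$ is linearly independent over $\R$.
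\end{enumerate}
Let $\mathcal V$ be the set of pairs which are admissible by themselves. Let
$C_\bullet$ be the complex of oriented rational chains of the full simplex on
$\mathcal V$. The group $\GG$ is torsion free and acts properly on $\PP$, so
$C_\bullet$ is a free resolution of $\Q$ over $\Q[\GG]$. The admissible
simplices span a $\GG$-stable subcomplex $A_\bullet$.

To each generator $v$ of a ray of $\Sigma$ attach a diagonal matrix
$h_v\in\PP$, in such a way that $h_{\varepsilon v}=\varepsilon^2h_v$ for
$\varepsilon\in U$. We choose these matrices generically. The generators of a
cone lie in distinct orbits, so (b) excludes only countably many
hypersurfaces. Thus every cone of $\Sigma$ gives an admissible simplex. Let
$\bD\in A_{d-1}$ be the sum of the positively oriented simplices of the
$d$-dimensional cones in $D$.

The faces of these cones are paired by units, so
$\partial\bD=\sum_l(\varepsilon_l-1)\mathbf F_l$ with $\varepsilon_l\in U$
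and $\mathbf F_l\in A_{d-2}$. Since
$R(\varepsilon\mu)=R(\mu)+u(\varepsilon)N(\mu)$, we have in
$C_{d-2}\otimes_\GG\mathcal W$
\begin{equation}\label{eq:T}
 \partial(\bD\otimes R)=\mathbf T,\qquad
 \mathbf T=\sum_lu(\varepsilon_l)\,\mathbf F_l\otimes N .
\end{equation}
By \eqref{eq:u}, the chain $\mathbf T$ lies in $A_{d-2}\otimes_\GG W$.

\begin{lemma}\label{lem:chain}
There is a chain $\bB\in A_{d-1}\otimes_\GG W$ with $\partial\bB=\mathbf T$.
\end{lemma}

\begin{proof}
Since $C_\bullet$ is free, $C_\bullet\otimes_\GG W$ embeds in
$C_\bullet\otimes_\GG\mathcal W$. So $\mathbf T$ is a cycle, by
\eqref{eq:T}. The theorem of Li and Sun \cite[\S1.2]{LS} shows that a
congruence subgroup of $\mathrm{SL}_d(\Z)$ has no cohomology in degrees less
than $d-1$ with coefficients in a nontrivial irreducible finite-dimensional
representation of $\mathrm{SL}_d(\R)$. By duality, $H_{d-2}(\GG,W)=0$. Hence
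$\mathbf T=\partial\bB_0$ for some $\bB_0\in C_{d-1}\otimes_\GG W$.

We move $\bB_0$ into general position. Suppose that $K$ admissible sets of at
most $d-1$ elements are given, and that $q>dK$. Then there is a vertex
$(v,h)$ whose addition keeps all of them admissible. Indeed, the image of $v$
in $\mathbb F_q^{d-1}$ has to avoid fewer than $q$ proper subspaces. We can
also require $v\notin\fp$, and a residue class modulo $pq$ is not contained
in finitely many hyperplanes. The matrix $h$ has to avoid a set of measure
zero.

Using such cone points, define equivariant maps $\sd:C_e\to A_e$ for
$e\le d-1$ and $H:A_e\to A_{e+1}$ for $e\le d-2$. In degree zero put
$\sd=\mathrm{id}$ and $H=0$. On orbit representatives $\bs$ of positive
degree put
\[
 \sd\bs=a_\bs*\sd\partial\bs,\qquad
 H\bs=a'_\bs*(\bs-\sd\bs-H\partial\bs),
\]
where $a*$ denotes the cone with vertex $a$. The number of simplices
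occurring at each step is bounded in terms of $d$ alone, so the cone points
exist when $q$ exceeds a bound depending only on $d$. By induction, $\sd$ is
a chain map and $\partial H+H\partial=\mathrm{id}-\sd$. Thus
$\bB=\sd\bB_0+H\mathbf T$ has the required property.
\end{proof}

\subsection{The modular primitive}

For $\tau\in\HH$, $h\in\PP$ and $c,x\in F$, put $\lambda=c\tau+x$ and
$\mu=h\bar\lambda/y$. For $P\in W$ consider, modulo $d\tau$, the differential
form on $\HH\times\PP$
\begin{equation}\label{eq:Omega}
 \Omega_P=\sum_{c,x}\chi^\vee(c,x)P(\mu)e^{-\pi\langle\mu,\lambda\rangle}
   d\mu_1\wedge\dots\wedge d\mu_d
   =\Omega_P^0+d\bar\tau\wedge\Omega_P^1 .
\end{equation}
Here $\Omega_P^0$ and $\Omega_P^1$ are forms on $\PP$ depending on $\tau$.
The map $P\mapsto\Omega_P$ is $\GG$-equivariant. We record three further
properties.

First, $\lambda$ is holomorphic in $\tau$, so each term is closed modulo
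$d\tau$. This gives $\partial_{\bar\tau}\Omega_P^0=d\Omega_P^1$.

Secondly, $\chi^\vee$ is a combination of characteristic functions of
lattices $\fb\times\fb\mathfrak n^{-1}$ with $\mathfrak n$ integral. We take
$M$ in Section~\ref{sec:height} to lie in all these ideals $\mathfrak n$, so
that $\Gamma_0(M)$ preserves $\chi^\vee$. A modular substitution permutes the
terms, divides $\lambda$ by the factor of automorphy, and multiplies $\mu$ by
it. Hence $\Omega_P^0$ is modular of weight $2d$ on $\Gamma_0(M)$.

Thirdly, the forms and their derivatives decay exponentially along $h=rh_0$,
both as $r\to\infty$ and as $r\to0$, locally uniformly in $(\tau,h_0)$. For
$r\to\infty$ this is clear, since the term $\lambda=0$ vanishes. For $r\to0$
apply Poisson summation in $\lambda\in\C^d$. Each coefficient is a Hermitian
Gaussian times a polynomial of bidegree $(0,2d)$ or $(1,2d-1)$ in
$(\lambda,\bar\lambda)$. As $d\ge2$, its integral over $\C^d$ is zero.

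We regard a simplex with vertices $(v_i,h_i)$ as the parametrized cone
$t\mapsto h_t=\sum_it_ih_i$ in $\PP$. We put
$\int_{\bs\otimes P}\Omega^e=\int_\bs\Omega_P^e$, which is well defined on
$C_\bullet\otimes_\GG W$. The cones of $\bD$ consist of diagonal matrices, so
$u(h)$ is defined on them. Define
\begin{equation}\label{eq:E}
 \EE(\tau)=\int_\bD u(h)\,\Omega_N^0-2\int_\bB\Omega^0 .
\end{equation}
This is a smooth function which is modular of weight $2d$ on $\Gamma_0(M)$.

The map $\sum_it_iv_i\mapsto\sum_it_ih_{v_i}$ is equivariantly homotopic to
$v\mapsto v^2/N(v)^{1/d}$, by linear interpolation of logarithms. Therefore
$\bD$ covers the space $\R_{>0}^d/U^2$ of diagonal matrices modulo units with
degree one. This allows us to unfold integrals of $U$-invariant forms over
$\bD$.

We apply \eqref{eq:poisson} to the sum over $x$, and complete the square. On
the cone of a simplex, the term of $\Omega_P^0$ indexed by $(c,\xi)$ becomes
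\begin{equation}\label{eq:term}
 \chi(c,\xi)\,e^{2\pi i\langle c,\xi\rangle\tau}\,y^{d/2}e^{-\pi y\varphi(t)}
 \Bigl(\int_{\R^d}P(h_t\eta)\det(h_1\eta,\dots,h_d\eta)
   e^{-\pi\langle h_tz,z\rangle}dz\Bigr)dt,
\end{equation}
where
\[
 \eta=-i(c+h_t^{-1}\xi)+y^{-1/2}z,\qquad
 \varphi(t)=\bigl\langle h_t^{-1}(h_tc-\xi),h_tc-\xi\bigr\rangle .
\]
With $r=\sum_it_i$, we have
\begin{equation}\label{eq:gauss}
 \varphi(t)+2\langle c,\xi\rangle
 =\langle h_tc,c\rangle+\langle h_t^{-1}\xi,\xi\rangle
 \gg r|c|^2+|\xi|^2/r\ge2|c||\xi| .
\end{equation}
So the terms with $c\xi\ne0$ may be summed and integrated in any order. The
same holds for $\Omega_P^1$, whose terms have the same exponential factor.
The terms with $c\xi=0$ do not depend on $\re\tau$.

\begin{lemma}\label{lem:dbar}
We have
$\displaystyle\frac{\partial\EE}{\partial\bar\tau}
 =\frac{i(-4)^dw\zeta_\fD}{2y^2}\sum_{j,\beta}a_jn_\beta\Theta_{j,\beta}$.
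\end{lemma}

\begin{proof}
Apply Stokes' theorem to $\partial_{\bar\tau}\Omega^0=d\Omega^1$. A unit
$\varepsilon$ changes $u(h)$ by $2u(\varepsilon)$. So the boundary terms of
the two integrals in \eqref{eq:E} cancel, by Lemma~\ref{lem:chain}, and
\[
 \partial_{\bar\tau}\EE=-\int_\bD du\wedge\Omega_N^1 .
\]
For $h=\operatorname{diag}(t_1,\dots,t_d)$, a term of $\Omega_N$ is
$\chi^\vee(c,x)\bigwedge_l(J_l\,dt_l/t_l+J_l'\,d\bar\tau)$. Since
$\partial_{\bar\tau}(\bar\lambda/y)=-i\lambda/(2y^2)$, the coefficients are
\[
 J_l=\mu_l^2e^{-\pi\mu_l\lambda_l},\qquad
 J_l'=-\frac{it_l}{2y^2}\mu_l\lambda_le^{-\pi\mu_l\lambda_l}.
\]
The corresponding term of $du\wedge\Omega_N^1$ is
$\chi^\vee(c,x)\sum_ja_jJ_j'\prod_{l\ne j}J_l\,\bigwedge_ldt_l/t_l$. We have
\[
 \int_0^\infty J_l\frac{dt_l}{t_l}=\frac1{\pi^2\lambda_l^2},\qquad
 \int_0^\infty J_l'\frac{dt_l}{t_l}=-\frac i{2\pi^2y|\lambda_l|^2}.
\]
Let $\nu=c\xi\ne0$. The Fourier transforms of these two functions in $x_l$
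are $-4|\xi_l|e^{2\pi i\nu_l\re\tau-2\pi|\nu_l|y}$ times $1_{\nu_l>0}$ and
$i/(8\pi y^2|\nu_l|)$, respectively. We unfold the terms with $c\xi\ne0$ and
use \eqref{eq:count}. Their contribution to $\partial_{\bar\tau}\EE$ is
\[
 -\frac{i(-4)^d2^dw}{8\pi y^2}\sum_{j,\beta}a_jn_\beta
   \sum_{\nu:\ \nu_l>0\text{ for }l\ne j}
   \frac{\sigma(\nu/\beta)}{|\nu_j|}e_\nu(\tau).
\]

By Lemma~\ref{lem:theta}, the two sides of the asserted identity differ by a
function of $y$ alone. After multiplication by $y^2$, this function is
modular of weight $2d-2>0$. Compare its transformation law under
$\tau\mapsto\tau/(M\tau+1)$ at the two points $-1/M\pm a+iy$, for generic
$a$. Their images have the same imaginary part, while the factors
$(M\tau+1)^{2d-2}$ are different. So the function is zero.
\end{proof}

\subsection{The behavior at the cusps}

\begin{lemma}\label{lem:cusp}
The function $\EE$ is bounded at every cusp. There are
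$L_1,\dots,L_d\in\LL$, independent of $u$, such that
\[
 \lim_{y\to\infty}\int_0^1(f\EE)(a+iy)\,da\ \in\
 \sum_ja_j\bigl(L_j-2(-4)^df_0\,\zeta_j(-1;\psi,D)\bigr)+\Q .
\]
\end{lemma}

\begin{proof}
We divide the terms of $\EE$ into three groups.

\emph{The terms with $c\xi\ne0$.} By \eqref{eq:gauss}, for any $K>0$ the sum
of all but finitely many of them is $O(e^{-Ky})$. Consider one of the
remaining terms on one simplex $\bs\otimes P$. Remove the factor
$\chi(c,\xi)e^{2\pi i\langle c,\xi\rangle\tau}$ from \eqref{eq:term},
integrate over $t$, and let $y\to\infty$.

If $\xi$ is not in the closed cone spanned by the vectors $h_ic$, then
$\varphi$ has a positive lower bound, and the limit is zero. Otherwise
condition (b) shows that the $h_ic$ are a basis and that $\xi$ lies in the
open cone. Then $\varphi$ has a unique zero, where $h_tc=\xi$ and
$\eta\to-2ic$. Laplace's method, in the variable $h_tc-\xi$, gives the limit
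\[
 (-4)^dP(\xi)\sgn\det(h_1c,\dots,h_dc)\in\Q .
\]
On $\bD$ this limit is multiplied by the value of $u(h_t)$ at the zero, which
is $\sum_ja_j\log|\xi_j/c_j|$.

Integration against $f$ multiplies each limit by
$\chi(c,\xi)f_{-\langle c,\xi\rangle}$. This factor is rational, since
$\langle c,\xi\rangle>0$ whenever the limit is nonzero. Hence $\bB$
contributes a rational number and $\bD$ contributes $\sum_ja_jL_j$ with
$L_j\in\LL$. The numbers $L_j$ do not depend on $u$, because $\bD$ does not.

\emph{The terms with $c=0$.} We use them in the form \eqref{eq:Omega}. The
substitution $h\mapsto yh$ shows that their sum $\EE_0$ is independent of
$\tau$, and it turns $\mu$ into $hx$. On diagonal matrices we have
$u(h)=2u(hx)-u(hx^2)$. The function $u(hx^2)$ is invariant under $U$, so its
contribution unfolds to
\[
 \sum_{x\in F^\times/U}\frac{\psi^\vee(x)}{N(x)^2}
   \int_{\R_{>0}^d}u(t)N(t)e^{-\pi\sum_lt_l}\,dt .
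\]
This vanishes by symmetry, since $\sum_ja_j=0$. Therefore
\[
 \EE_0=2I(\bD\otimes R-\bB),
\]
where the $\GG$-invariant cocycle \eqref{eq:I} is evaluated on the matrices
$h$ of the vertices.

The chain $\bD\otimes R-\bB$ is a cycle. Any two equivariant maps
$\mathcal V\to\PP$ induce homotopic chain maps. So the value does not change
if each vertex $(v,h)$ is sent to $(1-\delta)vv^{\mathsf T}+\delta h$
instead of $h$, for $0<\delta\le1$. All the simplices are admissible, so we
may let $\delta\to0$ and apply Proposition~\ref{prop:limit}. Since $\psi$
vanishes on the cones of $\Sigma$ of dimension less than $d$, we get
\[
 \EE_0\in-2(-4)^d\sum_ja_j\zeta_j(-1;\psi,D)+\Q .
\]
The contribution of this group to the limit is $f_0\EE_0$.

\emph{The terms with $c\ne0$ and $\xi=0$.} Their sum is integrable over each
cone, because the whole form and the other two groups are. The substitution
$h\mapsto h/y$ shows that the integral is a constant times $y^{-d}$. It
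contributes nothing to the limit.

At another cusp, $\EE$ is given by \eqref{eq:E} with $\chi^\vee$ replaced by
a translate under $\mathrm{SL}_2(\Z)$. The same division into three groups
shows that it is bounded.
\end{proof}

\subsection{Comparison of the real places}

\begin{proposition}\label{prop:compare}
The class $\hgt_j+\ell_j\in\R/\LL$ is independent of $j$.
\end{proposition}

\begin{proof}
Apply Stokes' theorem to the $\Gamma_0(M)$-invariant form $f\EE\,d\tau$ on
$\mathcal F_Y$. The cusps other than $\infty$ contribute nothing in the
limit, since $f$ vanishes there. Lemma~\ref{lem:dbar} and $\sum_ja_j=0$ give
\[
 \lim_{y\to\infty}\int_0^1(f\EE)(a+iy)\,da
   =(-4)^dw\zeta_\fD\sum_{j,\beta}a_jn_\beta\Phi_{j,\beta}.
\]
Consider the real numbers
\[
 \upsilon_j=w\zeta_\fD\sum_\beta n_\beta\Phi_{j,\beta}
   +2f_0\,\zeta_j(-1;\psi,D)-(-4)^{-d}L_j .
\]
They do not depend on $u$. By Lemma~\ref{lem:cusp}, we have
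$\sum_ja_j\upsilon_j\in\Q$ for every $u$ satisfying \eqref{eq:u}.

By Dirichlet's unit theorem, the vectors $(\log\varepsilon_j)_j$ with
$\varepsilon\in U$ span a $\Q$-structure on $\R^d/\R(1,\dots,1)$. The
solutions of \eqref{eq:u} form the dual $\Q$-structure. Hence
$(\upsilon_j)_j$ is the sum of a constant vector and a rational combination
of the vectors $(\log\varepsilon_j)_j$. In particular, $\upsilon_j$ is
independent of $j$ modulo $\LL$.

On the other hand, Proposition~\ref{prop:borcherds}, \eqref{eq:psi} and
$\sum_\beta n_\beta=E(-1)$ give
\[
 \upsilon_j\equiv wf_0\zeta_\fD E(-1)\,(2\hgt_j+2\ell_j+\kappa_0).
\]
The factor in front is a nonzero rational number, so the proposition follows.
\end{proof}

\section{From the height to the Selberg zeta function}
\label{sec:proof}

We allow any $d\ge1$ again. Two steps remain: we determine the common value
in Proposition~\ref{prop:compare}, and we pass from the height to the
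determinants of Laplacians.

\subsection{The sum over the real places}

Consider the Shimura curve over $F$ attached to the set consisting of all
real places and the primes dividing $\fD$. Let $\overline{\mathcal L}$ be its
arithmetic Hodge bundle, with the metric $\|dz\|=2\im z$, and let $L$ be the
generic fiber of this bundle. Yuan's theorem \cite[Theorem~1.1]{Yuan} states
that
\begin{equation}\label{eq:yuan}
 \frac{\widehat{\deg}\,\hat c_1(\overline{\mathcal L})^2}{2\deg L}
 =-\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac d2
  +\sum_{\mathfrak l\mid\fD}
   \frac{3N\mathfrak l-1}{4(N\mathfrak l-1)}\log N\mathfrak l .
\end{equation}
The left-hand side is independent of the level, by the projection formula.

\begin{theorem}\label{thm:height}
Every compact arithmetic surface $X$ attached to $B$ satisfies
$\hgt(X)\equiv-\ell_1-\frac12$.
\end{theorem}

\begin{proof}
Take the level so small that $L$ is the canonical bundle. Compute the
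arithmetic self-intersection from two rational sections over $F$ with
disjoint divisors. The finite places contribute an element of $\LL$. At the
$j$th real place the curve is a disjoint union of arithmetic surfaces
attached to $B_j$. By \eqref{eq:ht}, this place contributes
$2\deg(L)\hgt_j$ modulo $\LL$. So \eqref{eq:yuan} and \eqref{eq:sumell} give
\[
 \sum_j(\hgt_j+\ell_j)\equiv-\frac d2 .
\]
For $d\ge2$ all the summands are equal, by Proposition~\ref{prop:compare}.
Since $\R/\LL$ is a $\Q$-vector space, each of them is $-1/2$.
\end{proof}

\subsection{Riemann--Roch and proof of the main theorem}

Let $\Delta_k=\bar\partial^*\bar\partial$ be the Laplacian on sections of
$\omega^k$. Deligne's isomorphism \cite{Deligne87}
\[
 \det R\Gamma(X,\omega^k)^{\otimes12}
 \simeq\langle\omega,\omega\rangle^{\otimes(6k^2-6k+1)}
\]
is defined over $\Qb$. For the Quillen metric it is an isometry up to a
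constant, whose value is given by the theorem of Gillet and Soul\'e
\cite{GS}. In their normalization the $L^2$-metric uses the measure
$dA/2\pi$. By \eqref{eq:ht}, a nonzero algebraic element of
$\langle\omega,\omega\rangle$ has $-\log\|\cdot\|\equiv4(g-1)\hgt(X)$. The
isometry therefore reads
\begin{equation}\label{eq:RR}
 \log\frac{\pi^{r_k}{\det}'\Delta_k}{G_k}\equiv
 (g-1)\Bigl(\tfrac23(6k^2-6k+1)\hgt(X)+4\zeta'(-1)-\tfrac16\Bigr).
\end{equation}
For $k=1$, compare the case without marked points of
\cite[Theorem~A]{Freixas}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After multiplication by a rational constant, the nonzero eigenvalues of
$\Delta_k$ are the numbers $\lambda+k(k-1)$, where $\lambda$ runs over the
nonzero eigenvalues of $\Delta$, together with finitely many positive
integers \cite{DP}. The spectral zeta function is rational at $0$, so the
rescaling changes the determinant by an algebraic factor. Sarnak's formula
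\cite{Sarnak} is
\[
 \det\bigl(\Delta+s(s-1)\bigr)=Z_X(s)
 \Bigl(e^{2\zeta'(-1)-\frac14-s(s-1)}(2\pi)^{s-\frac12}
   \frac{\Gamma_2(s)^2}{\Gamma(s)}\Bigr)^{2g-2},
\]
where $\Gamma_2$ is the reciprocal of the Barnes $G$-function. Both
$\Gamma_2$ and $\Gamma$ are rational at positive integers. Hence
\begin{equation}\label{eq:detZ}
 {\det}'\Delta_k\sim Z_X^*(k)\,\pi^{(2k-1)(g-1)}
   \exp\Bigl((g-1)\bigl(4\zeta'(-1)-\tfrac12-2k(k-1)\bigr)\Bigr),
\end{equation}
and ${\det}'\Delta_1\sim{\det}'\Delta$. Combining \eqref{eq:RR} and
\eqref{eq:detZ}, we obtain
\[
 Z_X^*(k)\sim\pi^{-r_k-(2k-1)(g-1)}G_k
   \exp\Bigl(\tfrac23(g-1)(6k^2-6k+1)\bigl(\hgt(X)+\tfrac12\bigr)\Bigr).
\]
Theorem~\ref{thm:height} now gives \eqref{eq:main}. Together with
\eqref{eq:RR} for $k=1$, it also gives \eqref{eq:det}.

Suppose finally that $F/\Q$ is Galois. The automorphisms of $F$ permute the
real places transitively. They carry Shintani domains to Shintani domains and
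systems of representatives to systems of representatives. By
Lemma~\ref{lem:choices}, the numbers $\ell_j$ are then all congruent, and the
last assertion follows from \eqref{eq:sumell}.
\end{proof}

\begin{remark}
Here is a numerical check of the normalizations, which is not used in the
proof. The Bolza surface $y^2=x^5-x$ is arithmetic with $F=\Q(\sqrt2)$. For
the basis $dx/y$, $x\,dx/y$ one has
\[
 G_1=\Bigl(\frac{\pi\,\Gamma(1/8)\Gamma(3/8)}
   {2\,\Gamma(5/8)\Gamma(7/8)}\Bigr)^2,\qquad
 \frac{\zeta_F'(-1)}{2\zeta_F(-1)}\approx0.579240 .
\]
The right-hand side of \eqref{eq:det} is then approximately $6.94116$.
Multiplying by $2^{-5/9}$ gives $4.72273$, which is the value of
${\det}'\Delta$ computed by Strohmaier and Uski \cite{SU}.
\end{remark}

\end{document}
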